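\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cD{\mathcal{D}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hyp}{hyp}

\begin{document}

\title[Local invariants of stable equivalences]{Local invariants of blocks under arbitrary stable equivalences of Morita type}
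\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let two $p$-blocks of finite groups be stably equivalent of Morita type over a complete discrete valuation ring of characteristic zero. With no assumption on the vertices or sources of the bimodule, we prove that their defect groups are isomorphic modulo the hyperfocal subgroups, and that their classes of Brauer elements of order $p$ are in bijection, with equivalent local Cartan matrices. The proofs use deformations of the regular bimodule over group algebras of $p$-groups, and the unique decomposition of positive definite lattices. We deduce that the defect group and the fusion system are preserved whenever the hyperfocal subgroup is cyclic or a Klein-four group. Finally, we describe the effect of an arbitrary Morita equivalence on the generalised decomposition numbers.
\end{abstract}

\maketitle

\section{Introduction}

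The subject of this paper is the amount of $p$-local structure that is preserved by an \emph{arbitrary} equivalence between blocks of finite groups. We work over a complete discrete valuation ring $\cO$ of characteristic zero with algebraically closed residue field $k$ of characteristic $p>0$.

Our motivation is Scott's question \cite{Sco90} whether a block algebra over $\cO$ determines its defect group, together with the same question for the fusion system and the generalised decomposition numbers. A splendid Morita equivalence preserves all these data, so the questions concern the gap between Donovan's Conjecture, a proof of which has been announced in \cite{OAI26}, and Puig's Finiteness Conjecture. For principal $2$-blocks with dihedral defect groups, Koshitani and Lassueur \cite{KL20} showed that there is no gap. The Morita class of such a block determines its splendid Morita class, hence its generalised decomposition numbers, and its stable class determines its fusion system. Their proof rests on the Gorenstein--Walter classification. See \cite{KLTY26} for a recent sequel.

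For general blocks little is known. Roggenkamp and Scott \cite{RS87} and Weiss \cite{Wei88} proved that a finite $p$-group is determined by its $p$-adic group ring, and Puig \cite[\S8]{Pui99} extended this to nilpotent blocks. For an arbitrary block with defect group $D$, Linckelmann \cite{Lin18b} proved that the \emph{rank} of the quotient of $D$ by the focal subgroup is invariant under stable equivalences of Morita type. Over $k$, see \cite{NS18} for some particular defect groups and \cite{ZZ26} for nilpotent blocks.

We write $\hyp(\cF)$ for the hyperfocal subgroup of a fusion system $\cF$. For a Brauer element $(u,e)$ we write $C_e$ for the Cartan matrix of the block $e$ of the centraliser of $u$. Two integral symmetric matrices are \emph{equivalent} if they define isometric lattices over $\ZZ$. Our main theorem applies in particular to all Morita equivalences and all derived equivalences over $\cO$.

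\begin{Theorem}\label{Main}
Let $B$ and $B'$ be blocks of finite groups with defect groups $D$, $D'$ and fusion systems $\cF$, $\cF'$. Assume that $B$ and $B'$ are stably equivalent of Morita type over $\cO$.
\begin{enumerate}
\item[\rm(a)] There is an isomorphism $D/\hyp(\cF)\cong D'/\hyp(\cF')$.
\item[\rm(b)] There is a bijection $(u,e)\mapsto(u',e')$ between the conjugacy classes of Brauer elements of order $p$ of $B$ and of $B'$, commuting with powers prime to $p$, such that $C_e$ and $C_{e'}$ are equivalent. In particular, $e$ and $e'$ have the same defect and the same number of simple modules.
\item[\rm(c)] For $n\geq1$ and $y\in D/\hyp(\cF)$, let $C(B,n,y)$ be the orthogonal sum of the matrices $C_e$ over the classes of Brauer elements $(u,e)$ of order $p^n$ whose image in $D/\hyp(\cF)$ is conjugate to $y$. The isomorphism $y\mapsto y'$ in {\rm(a)} can be chosen such that $C(B,n,y)$ and $C(B',n,y')$ are equivalent for all $n$ and $y$.
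\end{enumerate}
\end{Theorem}

\begin{Remark}
For principal blocks, (a) says that $G/O^p(G)\cong G'/O^p(G')$. Part (a) implies the theorems of Roggenkamp--Scott and of Linckelmann quoted above. It fails over $k$, already for group algebras of $2$-groups \cite{GMR22}.
\end{Remark}

We do not settle Scott's question in general. We do settle it, for the fusion system as well, when the hyperfocal subgroup is cyclic or a Klein-four group. The quotient $D/\hyp(\cF)$ may then be any finite $p$-group. For recent work on the structure of these blocks, see \cite{HZZ26}.

\begin{Theorem}\label{Scott}
In the situation of Theorem~\ref{Main}, assume that $\hyp(\cF)$ is cyclic or a Klein-four group. Then there is an isomorphism $D\cong D'$ which carries $\cF$ to $\cF'$.
\end{Theorem}

To prove Theorem~\ref{Main}(a), we consider bimodules with a free action of a $p$-group $P$ whose module of coinvariants is the regular bimodule. These can be transported along any equivalence, and Weiss' theorem forces them to be $p$-permutation modules. The use of Weiss' results on bimodules goes back to \cite{Sco90,Pui99,HK02,Lin18b}. Our contribution here is to apply them to an auxiliary group $P$. Part (c) comes from a positivity argument in the spirit of the Berman--Higman theorem on integral group rings. Part (b) needs in addition a cohomological argument modelled on Carlson's connectedness theorem \cite{Car84}. The classification of the finite simple groups is not used.

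Section~\ref{sec:nota} fixes notation and collects quoted results. Section~\ref{sec:def} treats deformations of the regular bimodule, Section~\ref{sec:lat} the lattices of local Brauer characters, and Section~\ref{sec:p} the elements of order $p$. Theorems~\ref{Main} and~\ref{Scott} are proved in Sections~\ref{sec:proof} and~\ref{sec:small}. In Section~\ref{sec:dec} we obtain the following consequence, in which $\cD^{(u,e)}$ is the matrix of generalised decomposition numbers at $(u,e)$ and $\cD(B)$ is formed by all these matrices with $u\neq1$.

\begin{Corollary}\label{Dec}
Assume that $B$ and $B'$ are Morita equivalent over $\cO$, and identify $\Irr(B)$ with $\Irr(B')$ through the equivalence. Then $\cD(B')=\cD(B)S$ for a matrix $S$ which is invertible over $\ZZ[\zeta]$, where $\zeta$ is a root of unity of $p$-power order. Moreover:
\begin{enumerate}
\item[\rm(a)] if the equivalence is defined over the ring of Witt vectors $W(k)$, then $S$ has entries in $\ZZ$;
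\item[\rm(b)] for $u$ of order $p$ we have $\cD^{(u',e')}=\cD^{(u,e)}S_{(u,e)}$, where $S_{(u,e)}$ is a submatrix of $S$ invertible over $\ZZ[\zeta]$;
\item[\rm(c)] if $D$ has exponent $p$, or if for both blocks the matrices $C_e$ with $u^p\neq1$ are indecomposable as integral quadratic forms, then {\rm(b)} extends to a bijection between all classes of non-trivial Brauer elements.
\end{enumerate}
\end{Corollary}

Whether the Cartan matrix of a block can ever be decomposable in this sense was asked by Sambale \cite{Sam11}. We know of no example.

\section{Notation and quoted results}\label{sec:nota}

\subsection{Notation}
Let $G$ and $G'$ be finite groups and let $B=\cO Gb$ and $B'=\cO G'b'$ be blocks. Since equivalences survive extension of scalars, we assume that the field of fractions $K$ of $\cO$ contains a primitive $|G||G'|$-th root of unity. Modules are finitely generated left modules, and an $(\cO G,\cO G')$-bimodule is an $\cO[G\times G']$-module via $(g,h)m=gmh^{-1}$. We write $U^P$ and $U_P$ for the fixed points and the coinvariants of a group $P$ on a module $U$, and $\Delta T=\{(t,t)\mid t\in T\}$. Block idempotents over $k$ and over $\cO$ are identified.

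We fix a maximal $B$-Brauer pair $(D,e_D)$ with fusion system $\cF$. For $T\leq D$ we let $(T,e_T)$ be the Brauer pair contained in it. The map $u\mapsto(u,e_{\langle u\rangle})$ identifies the $\cF$-classes of elements of $D$ with the $G$-classes of Brauer elements of $B$. The largest elementary divisor of $C_{e_{\langle u\rangle}}$ is the order of a defect group of $e_{\langle u\rangle}$, which is the maximum of $|C_D(v)|$ over the $\cF$-conjugates $v$ of $u$.

We also fix a source idempotent $i\in B^D$ with $\Br_D(i)e_D\neq0$. Then $\Br_T(i)e_T=\Br_T(i)$ for all $T\leq D$, and $\cO Gi$ induces a Morita equivalence between $B$ and the source algebra $A=i\cO Gi$. The corresponding objects for $B'$ carry a prime. We refer to \cite{Lin18a} and \cite{AKO11} for these facts.

\subsection{Equivalences of block algebras}\label{ss:eq}
From now on $M$ is a $(B,B')$-bimodule inducing a stable equivalence of Morita type \cite{Bro94}. Thus $M$ is projective on either side and, with $M^*=\Hom_\cO(M,\cO)$,
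$$M\otimes_{B'}M^*\cong B\oplus(\text{proj}),\qquad M^*\otimes_BM\cong B'\oplus(\text{proj})$$
as bimodules. Every derived equivalence gives rise to such a bimodule \cite{Ric91}. If one of the blocks has defect zero, then so does the other, so we assume that $D\neq1\neq D'$.

The functors of tensoring with $M$ and with $M^*$ are exact, preserve projectives, and are adjoint to each other on both sides. On bimodules they induce inverse equivalences of stable categories. Hence the adjunction unit $B\to\End_{B'}(M)$, which is given by left multiplication, is a stable isomorphism of $(B,B)$-bimodules.

\subsection{The Brauer construction and Weiss' theorem}\label{ss:Br}
Let $U$ be a $p$-permutation $\cO X$-module for a finite group $X$, and let $T\leq X$ be a $p$-subgroup. We use the following facts from \cite{Bro85}.
The Brauer quotient $U(T)$ has as a $k$-basis the $T$-fixed elements of any $T$-stable basis of $U$.
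If $U$ is indecomposable, then $U(T)\neq0$ if and only if $T$ lies in a vertex of $U$.
If $T$ is a vertex, then $U(T)$ is a projective $k[N_X(T)/T]$-module and is the reduction of the Green correspondent of $U$.
Finally, the value of the character of $U$ at an element with $p$-part $u$ and $p'$-part $s$ is the value of the Brauer character of $U(\langle u\rangle)$ at $s$.

\begin{Theorem}[{\cite{Wei88}, \cite[Theorem 1.2]{MSZ20}}]\label{Weiss}
Let $P$ be a normal subgroup of a finite $p$-group $X$ and let $U$ be an $\cO X$-lattice. If $U$ is free over $\cO P$ and $U^P$ is a permutation $\cO[X/P]$-module, then $U$ is a permutation $\cO X$-module.
\end{Theorem}

\subsection{Hyperfocal subgroups}
The subgroup $Q:=\hyp(\cF)\trianglelefteq D$ is generated by the elements $t^{-1}\alpha(t)$, where $t\in T\leq D$ and $\alpha\in\Aut_\cF(T)$ has order prime to $p$.

\begin{Theorem}[{\cite[Theorem 1.8]{Pui00}}]\label{Puig}
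The source algebra $A$ has a $D$-stable unitary subalgebra $A_1$ such that $A_1\cap Di=Qi$ and $A=\bigoplus_{dQ\in D/Q}A_1d$. In particular, $A$ is graded by $D/Q$, and $di$ has degree $dQ$ for $d\in D$.
\end{Theorem}

\begin{Lemma}\label{model}
If $Q$ is abelian, then $\cF$ is the fusion system of a group $L=Q\rtimes(E\rtimes P)$ with $D=Q\rtimes P$, where $E$ is a $p'$-group acting faithfully on $Q$ with $C_Q(E)=1$.
\end{Lemma}

\begin{proof}
By Alperin's fusion theorem, $\cF$-conjugate elements have conjugate images in $D/Q$. So all normal subgroups of $D$ containing $Q$ are strongly closed, and $C:=C_D(Q)$ has a central series of strongly closed subgroups. By \cite[Proposition I.4.6]{AKO11}, $C$ is normal in $\cF$, and clearly $C_D(C)\leq C$. By the model theorem \cite[Theorem III.5.10]{AKO11}, $\cF$ is the fusion system of a finite group $L$ with Sylow $p$-subgroup $D$ such that $C_L(C)\leq C\trianglelefteq L$.

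Now $Q=D\cap O^p(L)=C\cap O^p(L)$ is normal in $L$, so $O^p(L)=Q\rtimes E$ for a $p'$-group $E$. The group $C_E(Q)$ is a normal $p'$-subgroup of $L$, hence trivial. Since $O^p(L)$ has no non-trivial $p$-quotient, $Q=[Q,E]$ and $C_Q(E)=1$. The Frattini argument gives $L=Q\rtimes N_L(E)$, and we take $P=N_D(E)$.
\end{proof}

\subsection{Class functions}\label{ss:cf}
Class functions take their values in the subfield of $K$ generated by the $|G||G'|$-th roots of unity, and $\langle\ ,\ \rangle$ is the usual Hermitian product. Let $\CF(B)$ be the span of $\Irr(B)$, and $\CF^\circ(B)$ the subspace of functions vanishing on $p$-regular elements.

For a Brauer element $(u,e)$ and $\varphi\in\IBr(e)$, let $\varphi^u$ be the class function which vanishes outside the $p$-section of $u$ and satisfies $\varphi^u(us)=\varphi(s)$ for $p$-regular $s\in C_G(u)$. By Brauer's Second Main Theorem these functions form a basis of $\CF(B)$ as $(u,e)$ runs over class representatives, and $\chi=\sum d^u_{\chi\varphi}\varphi^u$ for $\chi\in\Irr(B)$. We set
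$$\Lambda_{(u,e)}:=\bigoplus_{\varphi\in\IBr(e)}\ZZ\varphi^u,\qquad \Lambda(B):=\bigoplus_{(u,e),\ u\neq1}\Lambda_{(u,e)}.$$
The second sum is orthogonal and spans $\CF^\circ(B)$. The Gram matrix of $\Lambda_{(u,e)}$ is $C_e^{-1}$.

Let $\mu$ be the character of $M$. The functor $M^*\otimes_B-$ induces the map
\begin{equation}\label{I}
I:\CF(B)\to\CF(B'),\qquad I(f)(h)=\frac1{|G|}\sum_{g\in G}\mu(g^{-1},h^{-1})f(g),
\end{equation}
and $M\otimes_{B'}-$ induces its adjoint $I^*$. By \cite[\S1]{Bro90}, $\mu(g,h)$ is divisible in $\cO$ by $|C_G(g)|$ and by $|C_{G'}(h)|$. So $I$ and $I^*$ send $\cO$-valued functions to $\cO$-valued functions. Furthermore,
\begin{equation}\label{order}
\mu(g,h)=0\quad\text{unless the $p$-parts of $g$ and $h$ have the same order.}
\end{equation}
Indeed, if the orders differ, then the subgroup of order $p$ of $\langle(g,h)\rangle$ lies in $G\times1$ or in $1\times G'$. So $M$ is projective over that subgroup, and hence over $\langle(g,h)\rangle$.

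A projective bimodule induces the zero map on $\CF^\circ(B)$. Therefore $I$ restricts to a bijective isometry $\CF^\circ(B)\to\CF^\circ(B')$ with inverse $I^*$.

\section{Deformations of the regular bimodule}\label{sec:def}

Let $P$ be a finite $p$-group. We begin with a well-known formula for the Brauer quotients of a module of coinvariants.

\begin{Lemma}\label{coinv}
Let $N$ be a $p$-permutation $\cO[X\times P]$-module which is free over $\cO P$, and let $T\leq X$ be a $p$-subgroup. For $\phi\in\Hom(T,P)$ set $T_\phi=\{(t,\phi(t))\mid t\in T\}$. Then $N(T_\phi)$ is free over $kC_P(\phi(T))$, and the projection $N\to N_P$ induces an isomorphism of $kC_X(T)$-modules
$$\bigoplus_{\phi}N(T_\phi)_{C_P(\phi(T))}\ \cong\ N_P(T),$$
where $\phi$ runs over representatives of the $P$-conjugacy classes in $\Hom(T,P)$.
\end{Lemma}

\begin{proof}
The projection sends $T_\phi$-fixed points to $T$-fixed points and commutes with relative traces. So the map is well defined and $C_X(T)$-linear. Choose a $(T\times P)$-stable basis $\Omega$ of $N$. The group $P$ acts freely on $\Omega$, which gives the first claim, and its orbits form a $T$-stable basis of $N_P$.

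An orbit $P\omega$ is fixed by $T$ if and only if $\omega$ is fixed by $T_\phi$ for some $\phi$, which is then unique. Replacing $\omega$ by $y\omega$ conjugates $\phi$ by $y$. Thus the $T$-fixed $P$-orbits correspond to the $C_P(\phi(T))$-orbits on the sets $\Omega^{T_\phi}$.
\end{proof}

A \emph{$P$-deformation of $B$} is a $(B,B)$-bimodule $N$ on which $P$ acts by bimodule automorphisms, such that $N$ is free over $\cO P$ and $N_P\cong B\oplus(\text{proj})$. We view it as an $\cO[G\times G\times P]$-module. For $T\leq G$ and $\phi\in\Hom(T,P)$ we now write $T_\phi=\{(t,t,\phi(t))\mid t\in T\}$.

\begin{Proposition}\label{def}
Let $N$ be a $P$-deformation of $B$. Then $N$ is a $p$-permutation module, and there is a homomorphism $\psi:D\to P$, unique up to $P$-conjugacy, with the following properties.
\begin{enumerate}
\item[\rm(a)] For $1\neq T\leq D$ and $\phi\in\Hom(T,P)$, we have $e_TN(T_\phi)\neq0$ if and only if $\phi$ is conjugate to $\psi|_T$.
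\item[\rm(b)] $\hyp(\cF)\leq\ker\psi$.
\item[\rm(c)] $N$ is the direct sum of an indecomposable module with vertex $D_\psi$ and a projective module.
\end{enumerate}
\end{Proposition}

\begin{proof}
As $N$ is free over $\cO P$, we have $N^P\cong N_P$, and this is a $p$-permutation module. Theorem~\ref{Weiss}, applied to a Sylow $p$-subgroup of $G\times G\times P$, shows that $N$ is a $p$-permutation module.

(a) Let $(T,e)$ be a $B$-Brauer pair with $T\neq1$. Then $N_P(\Delta T)=kC_G(T)\Br_T(b)$, so Lemma~\ref{coinv} gives an isomorphism of bimodules
\begin{equation}\label{loc}
\bigoplus_\phi\big(eN(T_\phi)\big)_{C_P(\phi(T))}\ \cong\ kC_G(T)e.
\end{equation}
The right-hand side is indecomposable. Hence $eN(T_\phi)\neq0$ for exactly one class of homomorphisms $\phi$. Let $\psi$ represent the class attached to $(D,e_D)$.

The subspace $iN$ is a direct summand of $N$ as a $D_\psi$-module, and
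$$(iN)(T_{\psi|_T})=\Br_T(i)N(T_{\psi|_T})\subseteq e_TN(T_{\psi|_T})\qquad(T\leq D).$$
For $T=D$ the left-hand side is non-zero, because by \eqref{loc} it maps onto $\Br_D(i)kC_G(D)e_D$. As $iN$ is a permutation $D_\psi$-module, the left-hand side is then non-zero for all $T\leq D$. This proves (a).

(b) Let $\alpha\in\Aut_\cF(T)$ have order prime to $p$, where $T\neq1$. It is induced by some $g\in N_G(T,e_T)$. The element $(g,g,1)$ maps $e_TN(T_{\phi\alpha})$ isomorphically onto $e_TN(T_\phi)$. By (a) there is $y\in P$ with $\psi(\alpha(t))=y\psi(t)y^{-1}$ for all $t\in T$. Choose a power $m$ of $p$ with $y^m=1$ and $\alpha^m=\alpha$. Iterating $m$ times gives $\psi(\alpha(t))=\psi(t)$.

(c) Decompose $N$ into indecomposable summands. Exactly one of them, say $N_0$, has non-projective coinvariants. A vertex of a summand $U$ meets $P$ trivially, so it is the graph of a homomorphism from a subgroup $T\leq G\times G$ to $P$. By Lemma~\ref{coinv}, $U_P(T)\neq0$. It follows that the summands other than $N_0$ are projective, and that the vertices of $N_0$ have order at most $|D|$. Since $N(D_\psi)\neq0$, the group $D_\psi$ is a vertex of $N_0$.
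\end{proof}

We call $\psi$ the \emph{type} of $N$. For the rest of the paper we set $P:=D/Q$, where $Q=\hyp(\cF)$, and we let $\pi:D\to P$ be the projection.

\begin{Lemma}\label{exist}
There is a $P$-deformation $N$ of $B$ of type $\pi$.
\end{Lemma}

\begin{proof}
Grade $A$ by $P$ as in Theorem~\ref{Puig}. Make $A\otimes_\cO\cO P$ into an $(A,A)$-bimodule by
$$a(m\otimes w)a'=ama'\otimes xw\qquad(a\text{ of degree }x\in P),$$
and let $y\in P$ act by $m\otimes w\mapsto m\otimes wy^{-1}$. This action is free, commutes with the bimodule structure, and has coinvariants $A$. Hence
$$N:=\cO Gi\otimes_A(A\otimes_\cO\cO P)\otimes_Ai\cO G$$
is a $P$-deformation of $B$, and $iNi\cong A\otimes_\cO\cO P$. The element $(d,d,\pi(d))$ acts on the latter by $m\otimes w\mapsto dmd^{-1}\otimes\pi(d)w\pi(d)^{-1}$. So $A\otimes1$ is a direct summand of the $D_\pi$-module $iN$. Its Brauer quotient is $A(\Delta D)\neq0$. Therefore $e_DN(D_\pi)\neq0$.
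\end{proof}

We fix such an $N$ and set $N':=M^*\otimes_BN\otimes_BM$.

\begin{Proposition}\label{hyp}
The module $N'$ is a $P$-deformation of $B'$. Its type $\pi':D'\to P$ is surjective, with kernel $Q':=\hyp(\cF')$.
\end{Proposition}

\begin{proof}
As $M$ and $M^*$ are projective over $B$, the $\cO P$-module $N'$ is a summand of a sum of copies of $N$. So it is free. Moreover $N'_P\cong M^*\otimes_BN_P\otimes_BM\cong B'\oplus(\text{proj})$. This proves the first claim.

Let $P_1=\pi'(D')$. By Proposition~\ref{def}(c), $N'$ is projective relative to $G'\times G'\times P_1$. By Higman's criterion its identity map is $\Tr_{P_1}^P(\theta)$ for a bimodule endomorphism $\theta$ commuting with $P_1$. Tensoring with $M$ and $M^*$, we see that $M\otimes_{B'}N'\otimes_{B'}M^*$ is projective relative to $G\times G\times P_1$. So is its direct summand $N$. As $N(D_\pi)\neq0$ and $\pi$ is surjective, we get $P_1=P$.

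By Proposition~\ref{def}(b), $\pi'$ induces a surjection $D'/Q'\to D/Q$. By symmetry $|D'/Q'|\leq|D/Q|$, so this surjection is an isomorphism.
\end{proof}

\section{The lattices of local Brauer characters}\label{sec:lat}

In this section a \emph{lattice} is a free $\ZZ$-module of finite rank with a positive definite rational symmetric bilinear form. By Eichler's theorem \cite[105:1]{OMe63}, a lattice is in exactly one way an orthogonal sum of indecomposable sublattices, which we call its \emph{components}. In particular, every orthogonal summand is a sum of components.

Let $\zeta\in K$ be a root of unity of order $p^a=(|G||G'|)_p$, and let $R=\ZZ[\zeta]$. For a lattice $\Lambda$ we extend the form to a Hermitian form on $R\Lambda=R\otimes_\ZZ\Lambda$. The next lemma is of the kind studied by Kitaoka \cite[Chapter 7]{Kit93}, and we use his method of minimal vectors.

\begin{Lemma}\label{Kit}
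Let $S:R\Lambda\to R\Lambda'$ be a bijective $R$-linear isometry. Then there is a bijective isometry $J:\Lambda\to\Lambda'$ such that on each component of $\Lambda$ we have $S=\theta J$ for some $\theta\in\langle\zeta\rangle$.
\end{Lemma}

\begin{proof}
By a \emph{coset} we mean a coset of the subgroup of order $p$ in $\langle\zeta\rangle$. The sums over the cosets generate the $\ZZ$-linear relations among the elements of $\langle\zeta\rangle$. The trace to $\QQ$ of $\theta\in\langle\zeta\rangle$ is $p^{a-1}(p-1)$ if $\theta=1$, is $-p^{a-1}$ if $\theta$ has order $p$, and is $0$ otherwise. Hence for $x=\sum_\theta\theta x_\theta$ with $x_\theta\in\Lambda$,
$$\Tr_{\QQ(\zeta)/\QQ}\langle x,x\rangle=p^{a-1}\sum_{\{\theta,\theta'\}}\langle x_\theta-x_{\theta'},x_\theta-x_{\theta'}\rangle,$$
the sum being over the pairs of distinct elements lying in a common coset.

If $x\neq0$, then $x_\theta$ is non-constant on some coset. That coset contributes at least $p-1$ non-zero terms, and exactly $p-1$ only if all but one of its values coincide. So the non-zero vectors minimising the left-hand side are the $\theta v$ with $v$ a minimal vector of $\Lambda$. Consequently $S(v)=\theta v'$ for such a $v$, with $\theta\in\langle\zeta\rangle$ and $v'\in\Lambda'$.

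Project $\Lambda$ and $\Lambda'$ orthogonally onto $v^\perp$ and $v'^\perp$ and use induction on the rank. We obtain an orthogonal decomposition $\QQ\Lambda=\bigoplus_{\theta\in\Theta}V_\theta$ and a rational isometry $J:\QQ\Lambda\to\QQ\Lambda'$ with $S=\theta J$ on $V_\theta$. Here $\Theta=\langle\zeta\rangle$ if $p$ is odd, and $\Theta$ is a transversal of $\{\pm1\}$ in $\langle\zeta\rangle$ if $p=2$.

Let $w\in\Lambda$ have projections $w_\theta\in V_\theta$, so that $\sum_\theta\theta Jw_\theta\in R\Lambda'$. We claim that $w_\theta\in\Lambda$. If $p=2$, then $\Theta$ is a basis of $R$, so $Jw_\theta\in\Lambda'$ and $w_\theta=\theta S^{-1}Jw_\theta\in R\Lambda\cap\QQ\Lambda=\Lambda$. If $p$ is odd, take $\theta'\neq\theta$ in the coset of $\theta$. Then $J(w_\theta-w_{\theta'})\in\Lambda'$, and applying $S^{-1}$ gives $\theta^{-1}w_\theta-\theta'^{-1}w_{\theta'}\in R\Lambda$. As $p\geq3$, the elements $\theta^{-1}$ and $\theta'^{-1}$ belong to a basis of $R$. So again $w_\theta\in\Lambda$.

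Thus $\Lambda$ is the orthogonal sum of the $\Lambda\cap V_\theta$, and each component lies in one $V_\theta$. Finally $RJ(\Lambda)=S(R\Lambda)=R\Lambda'$, whence $J(\Lambda)=\Lambda'$.
\end{proof}

\begin{Lemma}\label{int}
We have $I(R\Lambda(B))=R\Lambda(B')$.
\end{Lemma}

\begin{proof}
Generalised decomposition numbers lie in $R$, and $\det C_e$ is a power of $p$. So $\langle\varphi^u,\chi\rangle\in R[1/p]$ for all $\chi\in\Irr(B)$. As $I$ maps $\ZZ\Irr(B)$ into $\ZZ\Irr(B')$, the coordinates of $I(\varphi^u)$ in the basis of \S\ref{ss:cf} lie in $R[1/p]$.

The function $I(\varphi^u)$ is $\cO$-valued, and the Brauer character table of a finite group is invertible over $\cO$. So these coordinates also lie in $\cO$. Since $R$ has only one prime ideal above $p$, we have $R[1/p]\cap\cO=R$. This gives one inclusion, and the same argument for $I^*$ gives the other.
\end{proof}

\begin{Proposition}\label{J}
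There is a bijective isometry $J:\Lambda(B)\to\Lambda(B')$ which agrees with $I$ on each component up to a factor in $\langle\zeta\rangle$. Suppose that $J$ maps a component of $\Lambda_{(u,e)}$ into $\Lambda_{(v,f)}$, where $u\in D$, $v\in D'$, $e=e_{\langle u\rangle}$ and $f=e'_{\langle v\rangle}$. Then $u$ and $v$ have the same order, and $\pi(u)$ and $\pi'(v)$ are conjugate in $P$.
\end{Proposition}

\begin{proof}
The existence of $J$ follows from Lemmas~\ref{Kit} and~\ref{int}, and the statement on orders from \eqref{order}.

Let $V$ be a $KP$-module with character $\eta$. Let $\nu$ be the character of the bimodule $(N\otimes_\cO V)_P$, and let $\tau_\eta$ be the endomorphism of $\CF(B)$ induced by tensoring with this bimodule. Writing $\chi_N$ for the character of $N$, we have
$$\tau_\eta(\gamma)(g)=\frac1{|G|}\sum_{h\in G}\nu(g,h)\gamma(h),\qquad \nu(g,h)=\frac1{|P|}\sum_{y\in P}\chi_N(g,h,y)\eta(y).$$
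We evaluate $\chi_N$ by means of \S\ref{ss:Br} and Lemma~\ref{coinv}. This shows that $\nu(g,h)=0$ unless the $p$-parts of $g$ and $h$ are conjugate. For a $p$-element $x\neq1$ and $p$-regular $s,t\in C_G(x)$ it gives
$$\nu(xs,xt)=\sum_{c}\eta(y_c)\beta_c(s,t).$$
Here $(x,c)$ runs over the Brauer elements of $B$ with first entry $x$, the function $\beta_c$ is the Brauer character of the bimodule $kC_G(x)c$, and $y_c$ is the image of $x$ under the homomorphism attached to $(\langle x\rangle,c)$ by \eqref{loc}. The operator with kernel $\beta_c$ is the projection onto the span of $\IBr(c)$. By Proposition~\ref{def}(a), $\tau_\eta$ therefore acts on $\Lambda_{(u,e)}$ as the scalar $\eta(\pi(u))$. (So $\tau_\eta$ is an instance of the Brou\'e--Puig $*$-construction.)

In the same way, the operator $\tau'_\eta$ defined by $N'$ acts on $\Lambda_{(v,f)}$ as $\eta(\pi'(v))$. By the definition of $N'$ we have $\tau'_\eta=I\tau_\eta I^*$, so $\tau'_\eta I=I\tau_\eta$ on $\CF^\circ(B)$. Hence $\eta(\pi(u))=\eta(\pi'(v))$ for all characters $\eta$ of $P$.
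\end{proof}

\section{Brauer elements of order $p$}\label{sec:p}

Proposition~\ref{J} allows different components of $\Lambda_{(u,e)}$ to be sent to different Brauer elements. We now exclude this when $u$ has order $p$.

\begin{Proposition}\label{one}
Let $(u,e)$ be a Brauer element of $B$ of order $p$. Consider the pairs $(v,f)$ where $v\in G'$ has order $p$ and $f$ is a block of $C_{G'}(v)$. Up to $G'$-conjugacy, there is at most one such pair for which $eMf$ is not projective as an $\cO\langle(u,v)\rangle$-module.
\end{Proposition}

\begin{proof}
Set $\Gamma=\langle u\rangle\times G'$ and $X=eM$, an $\cO\Gamma$-lattice. Let $t$ be a generator of $H^2(\langle u\rangle,\ZZ)$. We also write $t$ for its inflation to $\Gamma$, and for the restriction of the latter to any subgroup $Z=\langle(u,v)\rangle$ of order $p$. For $n\geq1$, multiplication by $t^n$ is an isomorphism $\hat H^0(Z,-)\to H^{2n}(Z,-)$. By Higman's criterion, an idempotent $\varepsilon\in\End_{\cO Z}(X)$ therefore satisfies
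\begin{equation}\label{Hig}
t^n\varepsilon=0\text{ in }H^{2n}(Z,\End_\cO(X))\iff\varepsilon(X)\text{ is projective over }\cO Z.
\end{equation}

We first compute the ring $H^*(\Gamma,\End_\cO(X))$ in positive even degrees. As $X$ is projective over $\cO G'$, inflation identifies this ring with $H^*(\langle u\rangle,\End_{\cO G'}(X))$. By \S\ref{ss:eq}, the algebra homomorphism $eBe\to\End_{\cO G'}(X)$ induces an isomorphism on the Tate cohomology of $\langle u\rangle$. So for $n\geq1$ multiplication by $t^n$ is a bijection
$$\bar A:=\hat H^0(\langle u\rangle,eBe)=(\cO/p\cO)C_G(u)e\ \longrightarrow\ H^{2n}(\Gamma,\End_\cO(X)).$$
Every element of $\bar A$ is represented by an $\cO\Gamma$-endomorphism of $X$. Since $e$ is a block, the centre of $\bar A$ is a local Artinian ring.

Assume now that $Xf$ is not projective over $Z=\langle(u,v)\rangle$. Let $C=\langle u\rangle\times C_{G'}(v)$ and $n=|C:Z|$. Let $\lambda$ be the linear character of $Z$ with first Chern class $t$, and let $\xi\in H^{2n}(C,\ZZ)$ be the top Chern class of $\Ind_Z^C\lambda$. As $Z$ is central in $C$, the class $\xi$ restricts to $t^n$ on $Z$. On every other subgroup of order $p$ of $C$ it restricts to zero, because there $\Ind_Z^C\lambda$ is a multiple of the regular representation.

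Regard $f$ as an $\cO C$-endomorphism of $X$, and put
$$\omega:=\mathrm{cores}_C^\Gamma(\xi f)\in H^{2n}(\Gamma,\End_\cO(X)).$$
Every $\cO\Gamma$-endomorphism of $X$ commutes with $f$, hence with $\omega$. So $\omega=t^nc$ with $c\in Z(\bar A)$.

Let $w\in G'$ have order $p$, and restrict $\omega$ to $Z_w=\langle(u,w)\rangle$ by the Mackey formula. The terms coming from the trivial subgroup vanish. A term with $Z_w\leq{}^gC$ vanishes unless $Z_w={}^gZ$, that is, unless $w={}^gv$. Hence
$$\omega|_Z=t^nf,\qquad \omega|_{Z_w}=0\quad\text{if $w$ is not conjugate to $v$.}$$
By \eqref{Hig} and the first equation, $\omega$ is not nilpotent. So $c$ is invertible, and there is $\alpha\in\End_{\cO\Gamma}(X)$ with $\alpha\omega=t^n\,\mathrm{id}_X$.

If $w$ is not conjugate to $v$, restricting this equation to $Z_w$ gives $t^n\,\mathrm{id}_X=0$, so $X$ is projective over $Z_w$. Restricting it to $Z$ and multiplying on the right by $1-f$ gives $t^n(1-f)=0$, so $X(1-f)$ is projective over $Z$. This proves the proposition.
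\end{proof}

\begin{Corollary}\label{bij}
There is a bijection $(u,e)\mapsto(u',e')$ between the classes of Brauer elements of order $p$ of $B$ and of $B'$ such that $J(\Lambda_{(u,e)})=\Lambda_{(u',e')}$. It sends $(u^j,e)$ to $(u'^j,e')$ for $j$ prime to $p$.
\end{Corollary}

\begin{proof}
Let $v\in G'$ have order $p$. Decompose $M=\bigoplus e_1Mf_1$ over the blocks $e_1$ of $C_G(u)$ and $f_1$ of $C_{G'}(v)$. As a function of the $p$-regular elements $s$ and $t$, the character of $e_1Mf_1$ at $(us,vt)$ is a linear combination of products $\varphi(s)\varphi'(t^{-1})$ with $\varphi\in\IBr(e_1)$ and $\varphi'\in\IBr(f_1)$. So by \eqref{I}, the part of $I$ which maps $R\Lambda_{(u,e)}$ to $R\Lambda_{(v,f)}$ is given by the character values of $eMf$ at the elements $(us,vt)$. These vanish if $eMf$ is projective over $\langle(u,v)\rangle$.

By Propositions~\ref{J} and~\ref{one}, we get $J(\Lambda_{(u,e)})\subseteq\Lambda_{(u',e')}$, where $(u',e')$ is the unique class for which $eMe'$ is not projective over $\langle(u,u')\rangle$. The same argument for $M^*$ shows that equality holds and that the correspondence is bijective. The last statement holds because $(u^j,u'^j)$ generates $\langle(u,u')\rangle$.
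\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Part (a) is Proposition~\ref{hyp}. We use the isomorphism induced by $\pi'$ to identify $D'/Q'$ with $P$. Part (b) follows from Corollary~\ref{bij}, as $\Lambda_{(u,e)}$ has Gram matrix $C_e^{-1}$.

For (c), let $\Lambda(B,n,y)$ be the sum of the $\Lambda_{(u,e)}$ with $u$ of order $p^n$ and $\pi(u)$ conjugate to $y$. Each component of $\Lambda(B)$ lies in one $\Lambda_{(u,e)}$, and $J$ maps it onto a component of $\Lambda(B')$. By Proposition~\ref{J}, $J$ therefore maps $\Lambda(B,n,y)$ onto $\Lambda(B',n,y)$. The Gram matrices of these lattices are the inverses of $C(B,n,y)$ and $C(B',n,y)$.
\end{proof}

\section{Cyclic and Klein-four hyperfocal subgroups}\label{sec:small}

The largest elementary divisor of the matrices $C(B,n,y)$ is $|D|$. So $|D|=|D'|$, and hence $|Q|=|Q'|$. If $Q$ is abelian, conjugation in $D$ defines a homomorphism $\rho:P\to\Aut(Q)$. If $Q'$ is abelian, we obtain $\rho':P\to\Aut(Q')$ in the same way, using $\pi'$. The main task is to compare $\rho$ and $\rho'$.

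\begin{Proposition}\label{cyc}
Assume that $Q$ is cyclic and non-trivial. Then $Q'$ is cyclic, and $\rho=\rho'$ as homomorphisms from $P$ to $(\ZZ/|Q|\ZZ)^\times$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{model}, $p$ is odd. By Proposition~\ref{def}(c), the restriction of $N$ to $G\times G$ is projective relative to the cyclic group $\Delta Q$. So it has a projective resolution whose terms have bounded rank, and then so does the bimodule $N'$. Since $N'(\Delta Q')\neq0$, the trivial module is a summand of the restriction of $N'$ to $\Delta Q'$. Hence $Q'$ has $p$-rank one, so it is cyclic.

Identify $G$ with $\Delta G$, and consider the $\cO P$-module
$$Y:=\Ext^2_{\cO[G\times G]}(B,N)\cong H^2(G,N).$$
Define $Y'$ in the same way from $N'$. By adjunction,
$$Y'\cong\Ext^2_{\cO[G\times G]}(M\otimes_{B'}M^*,N)\cong Y$$
as $\cO P$-modules. For $T\leq D$, write $T_\pi\leq G\times P$ for the graph of $\pi|_T$, and set
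$$Y_T:=H^2\big(G,\Ind_{T_\pi}^{G\times P}\cO\big)\cong\Ind_{\pi(T)}^P H^2(T\cap Q,\cO).$$
Here $H^2(T\cap Q,\cO)=\Hom(T\cap Q,K/\cO)\cong\cO/|T\cap Q|\cO$. So $Y_T$ is a cyclic module over the local ring $\cO P$, and is indecomposable or zero. The module $Y_D$ is $\cO/|Q|\cO$ with $y\in P$ acting as $\rho(y)^{-1}$. For $T<D$, the module $Y_T$ is not isomorphic to $Y_D$, even over $\cO$. We define $Y'_T$ for $T\leq D'$ similarly.

By Proposition~\ref{def}(c) and the Mackey formula, the restriction of $N'$ to $G'\times P$ is a summand of a sum of modules $\Ind_{T_{\pi'}}^{G'\times P}\cO$ with $T\leq D'$. So every indecomposable summand of $Y'$ is isomorphic to some $Y'_T$. It therefore suffices to prove that $Y_D$ is a summand of $Y$. Indeed, then $Y_D\cong Y'_T$ for some $T$, the $\cO$-module structure forces $T=D'$, and so $\rho=\rho'$.

Let $H=N_{G\times P}(D_\pi)$ and $H_0=H\cap G$. Then $H=H_0D_\pi$ and $H_0\cap D_\pi=Q$. Let $V$ be the projective $\cO[H/D_\pi]$-module lifting $N(D_\pi)$. By \S\ref{ss:Br} and the Green correspondence,
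$$\Ind_H^{G\times P}V=U\oplus U_1,$$
where $U$ is a summand of the restriction of $N$, and $U_1$ is a sum of trivial source modules with vertices $T_\pi$ for subgroups $T<D$. By the Krull--Schmidt theorem, $Y_D$ is not a summand of $H^2(G,U_1)$. So it is enough to show that $Y_D$ is a summand of
$$H^2\big(G,\Ind_H^{G\times P}V\big)\cong H^2(H_0,V)\cong\big(H^2(Q,\cO)\otimes_\cO V\big)^{H_0}.$$
The last isomorphism holds because $V$ is projective over $\cO[H_0/Q]$. For the same reason the right-hand side is free over $\cO/|Q|\cO$. The group $P$ acts on it through $D_\pi$, which acts trivially on $V$. Hence it is a sum of copies of $Y_D$, and it remains to see that it is non-zero.

Let $z\in Q$ have order $p$, so that $z\in Z(D)$. The $kH_0$-module $k\otimes_\cO H^2(Q,\cO)$ is dual to $W:=k\otimes_{\ZZ}\langle z\rangle$. For projective modules, fixed points and coinvariants are isomorphic. So what we need is a non-zero $kH_0$-homomorphism $N(D_\pi)\to W$.

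The natural map $N(D_\pi)\to N_P(\Delta D)\subseteq kC_G(D)$ is $H_0$-linear, and by \eqref{loc} its image contains $kC_G(D)e_D$. Compose it with the $H_0$-linear map $kC_G(D)\to W$ which sends $x\in\langle z\rangle$ to $1\otimes x$ and all other group elements to $0$. The support of $e_D$ consists of $p$-regular elements. If $s$ occurs in $e_D$ with coefficient $a\neq0$, then $zs^{-1}e_D$ is sent to $a\otimes z\neq0$. So the composite is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Scott}]
If $Q=1$, then $Q'=1$. In this case $D\cong P\cong D'$, and both fusion systems are those of the defect groups themselves.

Let $Q$ be cyclic and non-trivial, and let $L=Q\rtimes(E\rtimes P)$ be as in Lemma~\ref{model}. As $\Aut(Q)$ is cyclic and $E$ acts faithfully, $P$ centralises $E$, and $L$ is determined by $|Q|$, $|E|$ and $\rho$. By Proposition~\ref{cyc} it remains to compare $|E|$ and $|E'|$. There are $(p-1)/|E|$ classes of Brauer elements of order $p$ with $\pi(u)=1$. By Corollary~\ref{bij} and Proposition~\ref{J} this number is the same for $B'$. Hence $L\cong L'$.

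Let $Q$ be a Klein-four group. Then $|Q'|=4$, and by Lemma~\ref{model} the group $Q'$ is not cyclic. So $L=\mathfrak A_4\rtimes P$, where $P$ acts through a subgroup of $\mathfrak S_4$ which is trivial or generated by a transposition, and the same holds for $L'$. Thus $L$ is determined by $\ker\rho$, and $L'$ by $\ker\rho'$.

Let $1\neq y\in P$. If $y\in\ker\rho$, then $|C_D(y)|=4|C_P(y)|$. If $y\notin\ker\rho$, then every $u\in D$ with $\pi(u)$ conjugate to $y$ satisfies $|C_Q(u)|=2$, so $|C_D(u)|\leq2|C_P(y)|$. Hence $y\in\ker\rho$ if and only if one of the matrices $C(B,n,y)$ has an elementary divisor divisible by $4|C_P(y)|$. The same criterion holds for $B'$, so Theorem~\ref{Main}(c) gives $\ker\rho=\ker\rho'$. Again $L\cong L'$.

In both cases an isomorphism $L\cong L'$ can be chosen to map $D$ onto $D'$, and it then carries $\cF$ to $\cF'$.
\end{proof}

\section{Generalised decomposition numbers}\label{sec:dec}

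\begin{proof}[Proof of Corollary~\ref{Dec}]
Let $M$ induce the Morita equivalence, so that $I$ maps $\Irr(B)$ bijectively onto $\Irr(B')$. By \eqref{order}, $I$ commutes with the projections onto $\CF^\circ(B)$ and $\CF^\circ(B')$. The rows of $\cD(B)$ are the coordinate vectors of the projections of the characters $\chi\in\Irr(B)$ in the basis $(\varphi^u)$. So $\cD(B')=\cD(B)S$, where the rows of $S$ are the coordinate vectors of the $I(\varphi^u)$. By Lemma~\ref{int}, $S$ is invertible over $R$.

If $M$ is defined over $W(k)$, then the values of $\mu$ lie in a field generated by roots of unity of order prime to $p$. So do the values of all Brauer characters, and hence the entries of $S$. These entries also lie in $R$, so they are integers. This proves (a).

Part (b) follows from Proposition~\ref{J} and Corollary~\ref{bij}. If $D$ has exponent $p$, then so does $D'$ by Theorem~\ref{Main}(c), and (c) reduces to (b). Under the second hypothesis of (c), the lattices $\Lambda_{(u,e)}$ with $u^p\neq1$ are components, for both blocks, and so $J$ matches them bijectively.
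\end{proof}

\begin{Remark}
Corollary~\ref{Dec} also holds for derived equivalences, once the rows are multiplied by the signs of the associated perfect isometry. Indeed, a two-sided tilting complex can be chosen with all terms but one projective as bimodules, and the remaining term induces a stable equivalence of Morita type.
\end{Remark}

\end{document}
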